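\documentclass[12pt,oneside,reqno]{amsproc}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\en}{\mathfrak e}

\begin{document}

\title[Backward uniqueness]{Backward uniqueness through generic singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a mean curvature flow starting from a closed connected hypersurface, with only spherical and nondegenerate cylindrical singularities, is determined by any smooth open piece of any one time slice. This holds even after the flow has changed topology and lost components. In particular, the backward uniqueness conjecture of Daniels-Holgate and Hershkovits is true whenever one of the two surfaces is generic. The proof rests on a local dichotomy: two singular-time profiles either coincide, or differ by $|x|^{\alpha+o(1)}$ in every direction, with $\alpha$ in an explicit discrete set.
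\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces $M_t\subset\R^{n+1}$, $n\geq2$, move by mean curvature flow (MCF) if
\begin{align}
(\partial_tX)^\perp=-H\nu,
\end{align}
where $X$ is the position, $\nu$ the outer unit normal and $H$ the mean curvature. A smooth closed flow can be recovered from any of its time slices \cite{Hu}. At a singularity, however, part of the hypersurface collapses, and the rest may break into components that later disappear. We ask whether information is lost in this process.

Generic singularities are now well understood. For generic closed surfaces in $\R^3$, and for all closed mean convex hypersurfaces, the singularities are modelled on spheres and cylinders \cite{CCMS,BK,Wh2,HK}. After a further perturbation of the initial data they are nondegenerate and finite in number \cite{DHS}. The flow through them is unique forward in time \cite{HW,CHH,BL}. At the singular time the hypersurface has a universal leading profile, found by Gang and Wang \cite{GW} for $\Sp^1\times\R^3$ and by Sun, Wang and Xue \cite{SWX1} in general. For the backward direction, Daniels-Holgate and Hershkovits \cite[Conjecture 1]{DH} conjectured that if the outermost flows of two closed connected surfaces in $\R^3$ agree at some time before extinction, then they agree at all earlier times. We prove a stronger statement when one of the two flows is generic, by showing that the error term in the universal profile remembers the whole flow.

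We first fix the setting. A \emph{flow} is a unit-regular, cyclic, integral Brakke flow of finite entropy, and $M_t$ is the time $t$ slice of its space-time support. Blow-up sequences subconverge to flows. The supports converge as well, and the convergence is smooth near regular points of the limit \cite{Wh1}.

Let $1\leq k\leq n-1$, $m=n-k$ and $a=\sqrt{2m}$. Write $X=(x,z)\in\R^k\times\R^{m+1}$ and $\theta=z/|z|$. We say that $M$ has a \emph{cylindrical singularity} at $(0,0)$ if, after a rotation, the rescaled flow
\begin{align}
\tilde M_\tau=e^{\tau/2}M_t,\qquad \tau=-\ln|t|,\qquad y=e^{\tau/2}x,
\end{align}
converges to $\R^k\times\Sp^m_a$ with multiplicity one. Convergence along one sequence of times suffices \cite{CM}. We will use the following normal form, which builds on \cite{G,SX}.

\begin{thm}[{\cite[Theorem 1.4]{SWX2}}]\label{normal}
At a cylindrical singularity there are $K>0$ and $k_0\in\{0,\dots,k\}$ with the following property, after a rotation of $\R^k$. For large $\tau$, the part of $\tilde M_\tau$ in $\{|y|,|z|\leq K\sqrt\tau\}$ is a graph $|z|=v(y,\theta,\tau)=a+\eta(y,\theta,\tau)$ with $\|\eta\|_{C^2}\leq1$, and in the Gaussian $L^2$ norm
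\begin{align}\label{eq:normal}
\tau\eta\rightarrow\eta_0:=\frac a4\big(q(y)-2k_0\big),\qquad q(y):=y_1^2+\dots+y_{k_0}^2.
\end{align}
\end{thm}

The singularity is \emph{nondegenerate} if $k_0=k$. In that case $M_0$ is, near the origin, a graph $|z|=u_0(x,\theta)$, and by \cite{GW,SWX1}
\begin{align}\label{eq:profile}
u_0(x,\theta)=r_0(x)\big(1+o(1)\big),\qquad r_0(x):=\frac{\sqrt m\,|x|}{\sqrt{-2\ln|x|}}.
\end{align}
A \emph{horn} is a component of this graph over a small punctured ball $\{0<|x|<\delta\}$. There are two horns if $k=1$, and one otherwise.

We call a flow \emph{nondegenerate} if it has finitely many singular points, each spherical of multiplicity one or nondegenerate cylindrical. Much less will be asked of the competing flow. A flow is \emph{tame} at a point of its support if one of the following holds there.
\begin{itemize}
\item[(T1)] Some tangent flow is a hyperplane, round sphere or round cylinder of multiplicity one.
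\item[(T2)] $n=2$, and every tangent flow is $\sqrt{-t}\,\Sigma$ with multiplicity one, where $\Sigma$ is a smooth, connected, properly embedded shrinker whose flow satisfies (T1) at all points $(X,0)$, $X\neq0$, of its support.
\end{itemize}
A flow is tame if it is tame at all points with positive time. Flows of closed mean convex hypersurfaces are tame \cite{Wh2,HK}. So are the outermost and innermost flows of \emph{every} closed embedded surface in $\R^3$, by \cite[Theorems 1.1, 1.2 and 1.10]{BK}.

Our main result is the following.

\begin{thm}\label{main}
Let $M$ and $M'$ be flows in $\R^{n+1}$ starting from smooth, closed, connected, embedded hypersurfaces. Suppose that $M$ is nondegenerate and $M'$ is tame. If, for some $t_0>0$, the slice $M'_{t_0}$ contains a nonempty open subset of the regular part of $M_{t_0}$, then $M'_t=M_t$ for all $t\geq0$.
\end{thm}

\begin{cor}\label{cor}
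\begin{itemize}
\item[(i)] There is a $C^2$-dense set of closed connected embedded surfaces $M_0\subset\R^3$ with the following property. If the outermost flow of any closed connected embedded surface $M_0'$ agrees with the flow of $M_0$ at one time before the latter becomes extinct, then the two flows coincide.
\item[(ii)] The same holds in every dimension within the class of mean convex hypersurfaces.
\item[(iii)] A flow $M$ as in Theorem \ref{main} gains no symmetries, even locally. If an isometry of $\R^{n+1}$ maps a nonempty open subset of the regular part of $M_{t_0}$ into $M_{t_0}$, then it preserves the initial hypersurface.
\end{itemize}
\end{cor}

For example, after a dumbbell pinches in a nondegenerate way, either half determines the other. This comes from the next theorem, which goes beyond all orders of \eqref{eq:profile}. Set
\begin{align}\label{eq:defE}
\cE:=\Big\{l-1+\frac{j(j+m-1)}m\ \Big|\ j,l=0,1,2,\dots\Big\}.
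\end{align}

\begin{thm}\label{local}
Let $M$ and $M'$ have nondegenerate singularities at $(0,0)$, modelled on the same cylinder, with profiles $u_0$ and $u_0'$. Then either $u_0=u_0'$ for all small $|x|$, or there is $\alpha\in\cE$, $\alpha\geq1$, such that
\begin{align}\label{eq:local}
D(x):=\sup_{|x'-x|\leq r_0(x),\ \theta\in\Sp^m}|u_0-u_0'|(x',\theta)=|x|^{\alpha+o(1)}\quad\text{as }x\rightarrow0.
\end{align}
\end{thm}

In the setting of \cite{GW}, where $m=1$, the exponent $\alpha$ is an integer.

The closest earlier result is that of Daniels-Holgate and Hershkovits \cite{DH}. They prove backward uniqueness from the entire slice at the first singular time when the singularities are asymptotically conical, and deduce it for low entropy flows in $\R^4$. They announce the cylindrical case as future work. We follow their division of the problem into a decay estimate and a conditional uniqueness statement, but prove both differently. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} prove uniqueness for the conjugate linearized equation on the flow \emph{after} a nondegenerate singularity. Huang and Zhao \cite{HZ} study flows that converge super-exponentially to the cylinder itself. Theorem \ref{local} is a singular counterpart of space-like strong unique continuation for parabolic equations \cite{AV,EF}. We do not settle the conjecture of \cite{DH} when neither flow is nondegenerate.

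Our tools are the frequency function of Agmon--Nirenberg and Poon \cite{AN,Po}, and blow-up arguments in the style of \cite{Si}. The non-concentration estimate that these need plays the same role as the one in \cite{SWX1}. The main difficulty is that the metric of $\tilde M_\tau$ changes at the rate $1/\tau$, which is not integrable. We compute this rate with its sharp constant in Section \ref{sec:jacobi}, and cancel half of it in Section \ref{sec:freq} by a logarithmic correction of the Gaussian weight.

\section{Geometry of the flow up to the singular time}\label{sec:geom}

The facts in this section are essentially known, see \cite{G,GW,SX,SWX1}. We derive them from Theorem \ref{normal} in the form we need, which includes degenerate singularities.

The function $v$ on $\R^k\times\Sp^m$ satisfies
\begin{align}\label{eq:v}
v_\tau=\Delta_yv+\frac{\Delta_\theta v}{v^2}-\frac y2\cdot\nabla_yv+\frac v2-\frac mv-\frac{\nabla^2v(Z,Z)+v^{-3}|\nabla_\theta v|^2}{1+|\nabla_yv|^2+v^{-2}|\nabla_\theta v|^2},
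\end{align}
where $Z=(\nabla_yv,v^{-2}\nabla_\theta v)$. By interior estimates, \eqref{eq:normal} holds locally smoothly. The linearization at $v=a$ is
\begin{align*}
\cL=\Delta_y-\frac y2\cdot\nabla_y+\frac1{2m}\Delta_\theta+1.
\end{align*}
It is self-adjoint for $d\gamma=e^{-|y|^2/4}dy\,d\theta$. Products of Hermite polynomials and spherical harmonics form a basis of eigenfunctions, and the eigenvalues of $-\cL$ are the numbers $(\alpha-1)/2$ with $\alpha\in\cE$. Let $\zeta(y,\tau)$ be a standard cutoff, equal to $1$ for $|y|\leq\frac12\tau^{1/10}$ and supported in $|y|\leq\tau^{1/10}$.

\begin{lem}\label{barrier}
At a cylindrical singularity,
\begin{align}\label{eq:C0}
\sup_{|y|\leq K\sqrt\tau/2}\Big|v^2-2m-\frac{m\,q(y)}\tau\Big|\rightarrow0\quad\text{as }\tau\rightarrow\infty.
\end{align}
If the singularity is nondegenerate, then for every $f\in\ker\cL$,
\begin{align}\label{eq:proj}
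\int\zeta f\,v_\tau\,d\gamma=-\frac a{4\tau^2}\Big(\int(|y|^2-2k)f\,d\gamma+o(1)\Big).
\end{align}
\end{lem}

\begin{proof}
Put $\xi=v^2/m-2$ and $\xi_0=(q(y)-2k_0)/\tau$. Then $\cL\xi_0=0$, and $\tau(\xi-\xi_0)\rightarrow0$ locally uniformly. Choose $B$ with $|\xi-\xi_0|<B$ for $|y|\leq K\sqrt\tau$. Given $\epsilon\in(0,1)$ and $p\geq2$, we claim that for large $R$, and then large $\tau_0$,
\begin{align}\label{eq:bar}
|\xi-\xi_0|<g:=\epsilon\frac{|y|^2-|y|}\tau+g_*,\qquad g_*:=B\Big(\frac{|y|^2}{K^2\tau}\Big)^p+Be^{\tau_0-\tau}|y|^6,
\end{align}
on $\{R\leq|y|\leq K\sqrt\tau,\ \tau\geq\tau_0\}$.

The inequality holds on the parabolic boundary. At a first point where $\xi=b:=\xi_0\pm g$, we have $\nabla_\theta v=0$, and \eqref{eq:v} reads
\begin{align*}
\xi_\tau=\Big(\delta_{ij}-\frac{v_iv_j}{1+|\nabla_yv|^2}\Big)\Big(\xi_{ij}-\frac{m\,\xi_i\xi_j}{2v^2}\Big)+\frac{\Delta_\theta\xi}{v^2}-\frac y2\cdot\nabla_y\xi+\xi.
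\end{align*}
Since $v\geq a-1>0$ and $g_*\leq B$ at that point, it follows that
\begin{align*}
(\partial_\tau-\cL)g\leq|\partial_\tau\xi_0|+C|\nabla b|^2(1+|\nabla^2b|)\leq C_p\Big(\frac{|y|^2}{\tau^2}+\frac{g_*}{|y|^2}\Big).
\end{align*}
On the other hand, for large $R$ and $\tau_0$ a direct computation gives
\begin{align*}
(\partial_\tau-\cL)g\geq\frac{\epsilon|y|}{4\tau}-\frac{|y|^2}{\tau^2}+\frac{g_*}2.
\end{align*}
As $R\leq|y|\leq K\sqrt\tau$, these inequalities are incompatible for large $R$ and $\tau_0$. This proves \eqref{eq:bar}. Hence the upper limit in \eqref{eq:C0} is at most $m(\epsilon K^2+4^{-p}B)$, which is arbitrarily small.

Estimate \eqref{eq:bar} also gives $|\eta|\leq C(1+|y|^2)/\tau$. On the support of $\zeta$ the same bound holds for $\nabla\eta$ and $\nabla^2\eta$. To see this, apply the Schauder estimates to the difference between the unrescaled graph and the shrinking cylinder, on backward parabolic cylinders of size $\sqrt{|t|}$. Now write \eqref{eq:v} as $\eta_\tau=\cL\eta+\mathcal N$. Then $\tau^2|\mathcal N|\leq C(1+|y|)^4$ on the support of $\zeta$. Since $\eta_0$ does not depend on $\theta$, we have $\tau^2\mathcal N\rightarrow-\eta_0^2/(2a)$ locally uniformly. Also $\int\zeta f\cL\eta\,d\gamma=\int\eta\cL(\zeta f)\,d\gamma=o(\tau^{-2})$. Finally, the identity
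\begin{align*}
(y_i^2-2)^2=(y_i^4-12y_i^2+12)+8(y_i^2-2)+8
\end{align*}
shows that the projection of $\eta_0^2/(2a)$ to $\ker\cL$ is $\eta_0$. This proves \eqref{eq:proj}.
\end{proof}

Put $\ell(s):=-2\ln s$ and $\ell(0):=\infty$.

\begin{lem}\label{limits}
Let $M$ have a cylindrical singularity at $(0,0)$. Suppose that $x_j\rightarrow0$ in $\R^k$, $s_j\rightarrow0^+$, and
\begin{align*}
\frac{|x_j|^2}{s_j^2\,\ell(|x_j|)}\leq C,\qquad\frac{q(x_j)}{s_j^2\,\ell(|x_j|)}\rightarrow2T.
\end{align*}
Then the flows $s_j^{-1}\big(M_{s_j^2t}-(x_j,0)\big)$ converge to the shrinking cylinder $\mathcal C^T$ given by $|z|^2=2m(T-t)$. The convergence is smooth for $t<T$.
\end{lem}

\begin{proof}
For $t<0$ and bounded $x$, put $\tau_j=-\ln(s_j^2|t|)$ and $y_j=(x_j+s_jx)/(s_j\sqrt{|t|})$. Along indices with $|x_j|\leq s_j$ we have $|y_j|^2/\tau_j\rightarrow0$ and $T=0$. Along the others, $\tau_j/\ell(|x_j|)\rightarrow1$. In both cases $q(y_j)/\tau_j\rightarrow2T/|t|$ and $\limsup|y_j|^2/\tau_j\leq C/|t|$. By \eqref{eq:C0}, every subsequential limit agrees with $\mathcal C^T$ for very negative $t$. By the avoidance principle and unit regularity, it agrees with $\mathcal C^T$ for all $t$.
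\end{proof}

From here to the end of Section \ref{sec:compare}, the singularity of $M$ is nondegenerate. Define
\begin{align}\label{eq:scales}
\rho^2:=|x|^2+|t|,\qquad L:=\ell(\rho),\qquad r^2:=2m|t|+r_0(x)^2.
\end{align}
In pointwise estimates, $o(1)$ refers to $\rho\rightarrow0$. Considering $|x|^2\leq|t|$ and $|x|^2\geq|t|$ separately, we find
\begin{align}\label{eq:rL}
\frac{m|x|^2}L=r_0^2+o(r^2),\qquad r^2\asymp|t|+\frac{\rho^2}L.
\end{align}

Let $(x_j,z_j)\in M_{t_j}$, with $t_j\leq0$, tend to the space-time origin without being equal to it. Lemma \ref{limits} with $s_j=\max\{|z_j|,r(x_j,t_j)\}$ shows that $|z_j|/r(x_j,t_j)\rightarrow1$. Next apply the lemma with $s_j=r(x_j,t_j)$ to arbitrary $(x_j,t_j)\rightarrow(0,0)$. We conclude that for small $\delta_0$ the part of the flow in
\begin{align*}
\{|x|\leq\delta_0,\ |z|\leq2\sqrt m\,\delta_0,\ -\delta_0^2\leq t\leq0\}\setminus\{(0,0)\}
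\end{align*}
is a smooth graph $|z|=u(x,\theta,t)$, which at scale $r$ is $o(1)$-close to a shrinking cylinder in every $C^l$. In particular, the second fundamental form $A$ satisfies
\begin{align}\label{eq:geom}
u=r(1+o(1)),\qquad rA=\Pi+o(1),\qquad r^{l+1}\nabla^lA=o(1)\quad(l\geq1),
\end{align}
where $\Pi$ is the orthogonal projection onto the $\theta$ directions. We work only on this part of the flow, and decrease $\delta_0$ when necessary.

\section{Extension of the asymptotic profile to the velocity}\label{sec:jacobi}

We say that a function $W$ on the flow, smooth up to $t=0$ away from the origin, is an \emph{$\epsilon$-Jacobi field} if
\begin{align}\label{eq:jac}
\big|(\partial_t-\Delta-|A|^2)W\big|\leq\epsilon\,\big(H|\nabla W|+H^2|W|\big).
\end{align}
Here $\partial_t$ is the normal time derivative, and $\epsilon\geq0$ may be a function. When $\epsilon=0$ we speak of a Jacobi field. Both $H$ and $2tH+X\cdot\nu$ are Jacobi fields, see \cite{Sm}. The second is, up to scaling, the normal velocity of $\tilde M_\tau$. The goal of this section is its precise asymptotics.

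\begin{prop}\label{velocity}
The function $\Psi:=2t+X\cdot\nu/H$ satisfies
\begin{align}\label{eq:Psi}
\Psi=-\frac{|x|^2+2kt+o(\rho^2)}{L^2}.
\end{align}
\end{prop}

The idea is that \eqref{eq:proj} determines $\Psi$ where $|x|\lesssim\sqrt{|t|}$, while the maximum principle keeps $\Psi$ almost constant in time once $|t|\ll|x|^2$. We need three lemmas, which will also be applied to the difference of two flows.

We consider $\Phi=W/H^\sigma$ in two cases: $\sigma=1$ with $\epsilon=0$, and $\sigma=2$ with $\epsilon\leq\epsilon_0$ for a small constant $\epsilon_0$. We have
\begin{align*}
(\partial_t-\Delta)\Phi={}&2\sigma\nabla\ln H\cdot\nabla\Phi-(\sigma-1)\big(|A|^2-\sigma|\nabla\ln H|^2\big)\Phi\\
&+H^{-\sigma}(\partial_t-\Delta-|A|^2)W.
\end{align*}
Now $|A|^2\geq H^2/n$, $|\nabla H|=o(H^2)$ and $H\leq C|t|^{-1/2}$. So in both cases, for small $\epsilon_0$ and $\delta_0$,
\begin{align}\label{eq:sub}
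(\partial_t-\Delta)|\Phi|\leq|t|^{-1/2}|\nabla\Phi|\quad\text{where }\Phi\neq0.
\end{align}
Let $P(x_0,s)$ be the part of the flow with $|x-x_0|\leq s$ and $-s^2\leq t<0$, and put
\begin{align*}
\mu(x_0,s):=\sup_{P(x_0,s)}|\Phi|.
\end{align*}
All such regions are assumed to lie in $P(0,\delta_0)$.

\begin{lem}\label{maxp}
Let $p\geq1$, $s\leq S$ and $d^2=s^2+|x-x_0|^2$. Then
\begin{align*}
\mu(x_0,s)\leq C_p\sup_{t=-s^2,\ |x-x_0|\leq S}(s/d)^p|\Phi|+C_p(s/S)^p\mu(x_0,S).
\end{align*}
\end{lem}

\begin{proof}
Since $d$ is a function on $\R^{n+1}$, we have $|(\partial_t-\Delta)d^p|\leq C_ps^{-2}d^p$ and $|\nabla d^p|\leq ps^{-1}d^p$. For large $c=c(n,p)$, the function $B=(d/s)^p\exp\big(c(1-\sqrt{|t|}/s)\big)$ therefore satisfies $(\partial_t-\Delta)B>|t|^{-1/2}|\nabla B|$ for $-s^2\leq t<0$. Using \eqref{eq:sub}, compare $|\Phi|$ with a multiple of $B$ on $\{|x-x_0|\leq S,\ -s^2\leq t<0\}$.
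\end{proof}

\begin{lem}\label{compact}
Let $x_j\rightarrow0$, $s_j\rightarrow0$, $s_j\geq r_0(x_j)$ and $S_j/s_j\rightarrow\infty$. Let $W_j$ be $\epsilon_j$-Jacobi fields on $P(x_j,S_j)$ as above, with $\epsilon_j\rightarrow0$ uniformly on $P(x_j,Rs_j)$ for each $R$. Suppose that for some $a_j>0$,
\begin{align*}
\mu_j(x_j,Rs_j)\leq Ca_jR^p\quad\text{for }1\leq R\leq S_j/s_j.
\end{align*}
Then, after rescaling as in Lemma \ref{limits}, a subsequence of $\Phi_j/a_j$ converges locally uniformly on $\{t\leq0,\ t<T\}$ to $W_\infty/H^\sigma$. Here $W_\infty$ is a Jacobi field on $\mathcal C^T$, and $2mT=\lim r_0(x_j)^2/s_j^2$. If $\mu_j(x_j,s_j)\geq a_j/2$, then $W_\infty\not\equiv0$ at $t=-1$.
\end{lem}

\begin{proof}
The convergence follows from Lemma \ref{limits} and the parabolic $L^q$ estimates on backward cylinders. For the last statement, use Lemma \ref{maxp} with exponent $p+1$ and $S=S_j$. The second term on its right side is $o(a_j)$. At time $-s_j^2$ we have $(s_j/d)^{p+1}|\Phi_j|\leq Ca_js_j/d$. So at that time $|\Phi_j|\geq ca_j$ at some point with $d\leq Cs_j$.
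\end{proof}

\begin{lem}\label{liouville}
Let $W$ be a Jacobi field on $\mathcal C^T\cap\{t\leq0,\ t<T\}$.
\begin{itemize}
\item[(i)] Suppose $T=0$ and $|W|/H^\sigma\leq C(\rho^{\alpha_1+\sigma}+\rho^{\alpha_2+\sigma})$, where $-\sigma\leq\alpha_1\leq\alpha_2$. Then $W$ is a sum of terms $|t|^{\alpha/2}f_\alpha(x/\sqrt{|t|},\theta)$ with $\alpha\in\cE\cap[\alpha_1,\alpha_2]$ and $-\cL f_\alpha=\frac{\alpha-1}2f_\alpha$.
\item[(ii)] Suppose $T>0$, $W$ grows at most polynomially in $\rho$, and $W$ vanishes on a nonempty open subset of the slice $t=0$. Then $W\equiv0$.
\end{itemize}
\end{lem}

\begin{proof}
In the variables $\tau=-\ln(T-t)$ and $y=e^{\tau/2}x$, the function $w=e^{\tau/2}W$ solves $w_\tau=\cL w$ and grows polynomially in $y$. So the component of $W$ in the eigenspace indexed by $\alpha$ is $(T-t)^{\alpha/2}f_\alpha$ for a fixed $f_\alpha$. For (i), let $t\rightarrow0$ and $t\rightarrow-\infty$. For (ii), letting $t\rightarrow-\infty$ shows that only finitely many $f_\alpha$ are nonzero. Then $W(\cdot,0)$ is analytic, hence zero, and all $f_\alpha$ vanish.
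\end{proof}

\begin{proof}[Proof of Proposition \ref{velocity}]
We take $\sigma=1$ and $\Phi=\Psi$. The normal velocity of $\tilde M_\tau$ is $H\Psi/(2\sqrt{|t|})$. Hence $v_\tau=\frac a4\vartheta\,\Psi/|t|$, where $\vartheta$ is bounded on the support of $\zeta$ and tends to $1$ locally uniformly in $y$. Thus \eqref{eq:proj} becomes
\begin{align}\label{eq:proj2}
\int\zeta f\vartheta\,\Psi\,d\gamma=-\frac{|t|}{\tau^2}\Big(\int(|y|^2-2k)f\,d\gamma+o(1)\Big),\qquad f\in\ker\cL.
\end{align}

We first show that
\begin{align}\label{eq:Psibound}
\mu(0,s)\leq Cs^2\ell(s)^{-2}.
\end{align}
Put $\omega_j(s)=s^2(\ell(s)^{-2}+1/j)$ and $\Theta_j=\sup_{s\leq\delta_0}\mu(0,s)/\omega_j(s)$. This is finite, because $|\Psi|\leq C\rho^2$ by \eqref{eq:geom}. If \eqref{eq:Psibound} fails, then $\Theta_j\rightarrow\infty$. Choose $s_j$ with $\mu(0,s_j)\geq a_j/2$, where $a_j=\Theta_j\omega_j(s_j)$. Necessarily $s_j\rightarrow0$. The ratio $\omega_j(Rs_j)/\omega_j(s_j)$ is at most $CR^3$ for $1\leq R\leq\delta_0/s_j$, and it tends to $R^2$ for each $R>0$. By Lemmas \ref{compact} and \ref{liouville}(i), a subsequence of the rescaled $\Psi/a_j$ converges to $|t|f(x/\sqrt{|t|},\theta)$ with $0\neq f\in\ker\cL$. Divide \eqref{eq:proj2} at $t=-s_j^2$ by $a_j\geq\Theta_js_j^2\ell(s_j)^{-2}$. Dominated convergence gives $\int f^2d\gamma=0$, a contradiction.

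Now let $\Psi_s$ be the function $s^{-2}\ell(s)^2\Psi$ on the flow dilated by $1/s$. By \eqref{eq:Psibound} and the same two lemmas, every subsequential limit of $\Psi_s$ as $s\rightarrow0$ is of the form $|t|f$ with $f\in\ker\cL$. By \eqref{eq:proj2}, $f=-(|y|^2-2k)$. Therefore
\begin{align}\label{eq:Psis}
\Psi_s\rightarrow-(|x|^2+2kt)\quad\text{locally uniformly in }\{t<0\}.
\end{align}

It remains to reach $t=0$. Let $|x_0|\leq1$ and $\kappa\in(0,1)$. The function $\Psi_s+|x_0|^2$ is again a Jacobi field divided by $H$, and it is uniformly bounded on $P(x_0,1)$. At $t=-\kappa^2$ its size is at most $C(\kappa+|x-x_0|)+o(1)$, by \eqref{eq:Psis}. Lemma \ref{maxp} is scale invariant, and with $p=1$ it gives $\big|\Psi_s+|x_0|^2\big|\leq C\kappa+o(1)$ on $P(x_0,\kappa)$, uniformly in $x_0$. So \eqref{eq:Psis} is uniform on $P(0,1)$. Taking $s=\rho$ gives \eqref{eq:Psi}.
\end{proof}

\section{Propagation of infinite order vanishing}\label{sec:freq}

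The following is the key estimate. It says that vanishing to infinite order at the singular point spreads to a full neighbourhood in the singular-time slice.

\begin{prop}\label{key}
Let $W$ be an $\epsilon$-Jacobi field on $P(0,\delta_0)$ with $\epsilon\leq C\rho$. Suppose that $|W|\leq C_\Lambda\rho^\Lambda$ for every $\Lambda$. Then there are a ball $B$ about the origin and $c>0$ such that
\begin{align}\label{eq:gauss}
\int_{M_t\cap B}W^2\leq e^{-c/|t|}\quad\text{for all small }|t|.
\end{align}
\end{prop}

We begin with a general identity. Let a family of hypersurfaces move with normal velocity $\phi$. Let $Y$ be a tangential vector field, $V$ a function, and $\psi$ a function with compact support in space. Write $\partial^Y=\partial_\tau+Y\cdot\nabla$ and $\varpi=\phi H+\operatorname{div}Y$, and put
\begin{gather*}
\en=|\nabla\psi|^2+V\psi^2,\qquad I=\int\psi^2,\qquad E=\int\en,\qquad N=E/I,\\
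\cR=(-\Delta+V-N)\psi,\qquad F=\big(\partial^Y+\tfrac12\varpi-\Delta+V\big)\psi.
\end{gather*}
Integrals and norms are taken with respect to area.

\begin{lem}\label{freq}
Wherever $I>0$,
\begin{align}\label{eq:freq}
I'=-2E+2\langle F,\psi\rangle,\qquad IN'\leq-\|\cR\|^2+\|F\|^2+G,
\end{align}
where
\begin{align}\label{eq:defG}
G=\int-2(\phi A+\nabla Y)(\nabla\psi,\nabla\psi)-\psi\nabla\varpi\cdot\nabla\psi+(\partial^YV)\psi^2.
\end{align}
\end{lem}

\begin{proof}
Parametrize the hypersurfaces with velocity $\phi\nu+Y$. The metric then changes by the symmetric part of $2(\phi A+\nabla Y)$, and the area element changes at the rate $\varpi$. With $\dot\psi=\partial^Y\psi+\frac12\varpi\psi$ we get $I'=2\langle\psi,\dot\psi\rangle$ and $E'=2\langle(-\Delta+V)\psi,\dot\psi\rangle+G$. Since $\dot\psi=F-\cR-N\psi$ and $\cR\perp\psi$, it follows that $IN'=2\langle\cR,F-\cR\rangle+G$.
\end{proof}

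\begin{proof}[Proof of Proposition \ref{key}]
In this proof $X$, $A$, $H$ and $\nabla$ refer to $\tilde M_\tau$, while $\rho$, $r$ and $L$ keep the meaning \eqref{eq:scales}. Thus
\begin{align*}
|X|^2\asymp1+|y|^2=\rho^2/|t|,\qquad L=\tau-\ln(1+|y|^2)\leq\tau.
\end{align*}
Put $\varsigma=X\cdot\nu$. The normal velocity is $\phi=\varsigma/2-H$. The function $w=e^{\tau/2}W$ satisfies
\begin{align}\label{eq:w}
\big|\partial_\tau w-\Delta w+\tfrac12X\cdot\nabla w-(|A|^2+\tfrac12)w\big|\leq C\rho\,(|\nabla w|+|w|),
\end{align}
and $\phi$ solves the same equation with right side zero.

\smallskip
\emph{Step 1. Bounds on the geometry.} Let $\beta=r_0^2/r^2\in[0,1]$. We have $\phi=H\Psi/(2|t|)$, and $HA=m|t|r^{-2}(\Pi+o(1))$ by \eqref{eq:geom}. So Proposition \ref{velocity} and \eqref{eq:rL} give
\begin{align}\label{eq:sharp}
-2\phi A=\frac{\beta\Pi+o(1)}L.
\end{align}
Since $\varsigma A=2HA+2\phi A=(1-\beta)\Pi+o(1)$, we also have
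\begin{align}\label{eq:hess}
\nabla X^T=\mathrm{Id}-\varsigma A\geq\beta\Pi-o(1).
\end{align}
Put $\bar r=r/\sqrt{|t|}$, so that $\bar r^2\asymp1+|X|^2/L$. Proposition \ref{velocity} and interior estimates at scale $r$ give $|\nabla^l\phi|\leq C|X|^2L^{-2}\bar r^{-1-l}$. Hence
\begin{align}\label{eq:phi}
\begin{split}
&|\phi|\leq C|X|L^{-3/2},\qquad|\phi||A|+|\nabla\phi|+|\nabla^2\phi|\leq C\mathfrak b,\\
&\mathfrak b:=\min\{L^{-1},|X|^2L^{-2}\}\leq|X|L^{-3/2}.
\end{split}
\end{align}
Moreover $|A|\leq C$, $|\varsigma|\leq C(1+|X|L^{-3/2})$ and $|\nabla A|+|\nabla\varsigma|=o(1)$. We use the evolution equations
\begin{align*}
\partial_\tau|X|^2=2\phi\varsigma,\qquad\partial_\tau\varsigma=\phi-X\cdot\nabla\phi,\qquad\partial_\tau A^i_j=-\nabla^i\nabla_j\phi-\phi(A^2)^i_j,
\end{align*}
together with the equation for $\phi$. With \eqref{eq:phi} they give
\begin{align}\label{eq:time}
\big|\partial_\tau|X|^2\big|+|\partial_\tau\varsigma^2|+\big|\partial_\tau|A|^2\big|+|\partial_\tau H^2|+|\partial_\tau(\phi H)|\leq C|X|^2L^{-3/2}.
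\end{align}

\smallskip
\emph{Step 2. Two weights.} Let $\kappa(\tau)$ be either $0$ or $1/(4\tau)$, and let $b=\frac12-\kappa$. Fix a cutoff $\chi$ in the unrescaled variable $x$, equal to $1$ for $|x|\leq\delta/2$ and supported in $|x|<\delta$. We apply Lemma \ref{freq} with
\begin{gather*}
\psi=\chi\,e^{-K_0\tau}e^{-b|X|^2/4}\,w,\qquad Y=\kappa X^T,\qquad V=\Big(\frac1{16}-\frac{\kappa^2+\kappa'}4\Big)|X|^2+V_1,\\
V_1=\frac{b^2}4\varsigma^2-|A|^2-\frac\varpi2-\frac{nb+1}2+K_0,\qquad\varpi=\phi H+\kappa(n-2H^2-2\phi H).
\end{gather*}
The constant $K_0$ is chosen so that $V_1\geq1$. Then $V\asymp|X|^2$ and $N\geq1$ for large $\tau$.

The potential $V$ is the one for which $F=0$ if $\chi=1$ and the right side of \eqref{eq:w} vanishes. Indeed, in that case
\begin{align*}
\partial^Yw=\Delta w-bX\cdot\nabla w+(|A|^2+\tfrac12)w,
\end{align*}
and one conjugates by the weight, using $\Delta|X|^2=2n-2H\varsigma$, $H+\phi=\varsigma/2$ and $|X^T|^2=|X|^2-\varsigma^2$. In general, the terms with derivatives of $\chi$ are supported where $|X|^2\geq\delta^2e^\tau/4$. So for large $\tau$,
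\begin{align}\label{eq:F}
\|F\|^2\leq C\int\rho^2\en+\Gamma,\qquad\Gamma:=\exp(-10c_0e^\tau),\qquad c_0:=\delta^2/250.
\end{align}

By Step 1,
\begin{align*}
|\partial_\tau V|\leq CL^{-3/2}V,\qquad|\nabla V_1|=o(|X|),\qquad|\nabla\varpi|\leq C|X|L^{-3/2}+o(1)\kappa.
\end{align*}
In particular $Y\cdot\nabla V\leq(2+o(1))\kappa V$. For $\kappa=1/(4\tau)$, \eqref{eq:sharp} and \eqref{eq:hess} show that
\begin{align*}
-2(\phi A+\nabla Y)\leq\Big(\frac1L-\frac1{2\tau}\Big)\beta\Pi+\frac{o(1)}L,\qquad\text{and}\qquad2\kappa\leq\frac1L-\frac1{2\tau}.
\end{align*}
For $\kappa=0$ we use $|\phi||A|\leq C\mathfrak b$ instead. Inserting these bounds in \eqref{eq:defG}, we obtain
\begin{align}
G&\leq\int\Big(\frac{1+o(1)}L-\frac1{2\tau}\Big)\en&&\text{if }\kappa=\frac1{4\tau},\label{eq:G1}\\
G&\leq C\int\big(\mathfrak b+L^{-3/2}\big)\en&&\text{if }\kappa=0.\label{eq:G0}
\end{align}

Fix $\delta$ so small that, for large $\tau$, the $o(1)$ in \eqref{eq:G1} is at most $1/100$, and in both cases $\|F\|^2+\max\{G,0\}\leq E/100+\Gamma$. By \eqref{eq:freq},
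\begin{align}\label{eq:crude}
N'\leq\frac N{50}\quad\text{and}\quad N\leq-(\ln I)'\leq3N\qquad\text{whenever }I\geq100\,\Gamma.
\end{align}

For finer estimates put $J=\int V\en$. We have $\langle(-\Delta+V)\psi,V\psi\rangle=J+\int\psi\nabla V\cdot\nabla\psi$, with $|\nabla V|\leq C\sqrt V$ and $\|V\psi\|^2\leq J$. Therefore
\begin{align}\label{eq:J}
J\leq C\big(\|\cR\|^2+N^2I\big).
\end{align}
On the set $\{1+|y|^2\leq e^{\tau/10}\}$ we have $L\geq0.9\tau$ and $\rho^2\leq e^{-0.9\tau}$. The integral of $\en$ over its complement is at most $Ce^{-\tau/10}J$. Hence $\|F\|^2+G$ is at most $\frac2{3\tau}E+Ce^{-\tau/10}J+\Gamma$ in the case \eqref{eq:G1}, and at most $C\tau^{-3/2}E+C\tau^{-2}J+\Gamma$ in the case \eqref{eq:G0}. For large $\tau$, the multiple of $\|\cR\|^2$ coming from \eqref{eq:J} is absorbed in \eqref{eq:freq}. This leaves
\begin{align}
N'&\leq\frac2{3\tau}N+Ce^{-\tau/10}N^2+\Gamma/I&&\text{if }\kappa=\frac1{4\tau},\label{eq:N1}\\
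N'&\leq C\tau^{-3/2}N+C\tau^{-2}N^2+\Gamma/I&&\text{if }\kappa=0.\label{eq:N0}
\end{align}
Write $I_1,N_1$ for the quantities with $\kappa=1/(4\tau)$, and $I_0,N_0$ for those with $\kappa=0$.

\smallskip
\emph{Step 3. The corrected frequency grows sublinearly.} If $I_1\exp(c_0e^\tau)$ is bounded, then \eqref{eq:gauss} holds on the ball of radius $\sqrt{2c_0}$. Suppose that it is unbounded. Then there are arbitrarily large $\tau_1$ at which it is at least $1$ and has nonnegative derivative. By \eqref{eq:crude}, $N_1(\tau_1)\leq c_0e^{\tau_1}$. For $\tau\geq\tau_1$, as long as $I_1\geq\exp(-5c_0e^\tau)$, \eqref{eq:crude} gives
\begin{align*}
N_1\leq c_0e^{\tau_1}e^{(\tau-\tau_1)/50}\leq c_0e^\tau,\qquad\text{and hence}\qquad I_1\geq\exp(-3c_0e^\tau).
\end{align*}
So these bounds hold for all $\tau\geq\tau_1$. In particular $e^{-\tau/10}N_1$ and $\Gamma/I_1$ are integrable in $\tau$. Now \eqref{eq:N1} and \eqref{eq:crude} yield
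\begin{align}\label{eq:sublin}
N_1\leq C\tau^{2/3},\qquad I_1\geq\exp(-C\tau^{5/3}).
\end{align}

\smallskip
\emph{Step 4. The uncorrected frequency is bounded.} The integrand of $I_0$ is that of $I_1$ times $e^{-|X|^2/(8\tau)}$. By Jensen's inequality and \eqref{eq:sublin},
\begin{align*}
I_0\geq I_1e^{-CN_1/\tau}\geq\exp(-C\tau^{5/3}).
\end{align*}
Thus $\Gamma/I_0\leq e^{-\tau}$ for large $\tau$, and \eqref{eq:crude} applies to $I_0$. Since $I_0$ is bounded, the mean value theorem on intervals $[\tau,2\tau]$ gives arbitrarily large $\tau_2$ with $N_0(\tau_2)\leq C\tau_2^{2/3}$. For $\tau\geq\tau_2$, as long as $N_0\leq2N_0(\tau_2)$, \eqref{eq:N0} gives
\begin{align*}
(\ln N_0)'\leq C\tau^{-3/2}+C\tau_2^{2/3}\tau^{-2}.
\end{align*}
The integral of the right side over $[\tau_2,\infty)$ is at most $C\tau_2^{-1/3}$, which is less than $\ln2$ for large $\tau_2$. So $N_0$ is bounded, and $I_0\geq e^{-C\tau}$ by \eqref{eq:crude}. But the assumption $|W|\leq C_\Lambda\rho^\Lambda$ makes $I_0$ decay faster than every exponential. This contradiction proves the proposition.
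\end{proof}

\section{Comparison of two profiles at the singular time}\label{sec:compare}

The next lemma works in the opposite direction. Smallness on a short piece of a horn forces smallness at all larger scales. From now on $\sigma=2$.

\begin{lem}\label{scales}
Let $\Lambda>0$ with $\Lambda-2\notin\cE$. There are $\epsilon_\Lambda>0$ and $C_\Lambda$ with the following property. Suppose that $0<|x_0|\leq\epsilon_\Lambda$ and $r_0(x_0)\leq S\leq\epsilon_\Lambda$. Let $W$ be an $\epsilon_\Lambda$-Jacobi field on $P(x_0,S)$ such that $\Phi=W/H^2$ is bounded. Then for $r_0(x_0)\leq s\leq S$,
\begin{align}\label{eq:three}
\frac{\mu(x_0,s)}{s^\Lambda}\leq C_\Lambda\Big(\frac{\mu(x_0,S)}{S^\Lambda}+\frac1{r_0(x_0)^\Lambda}\sup_{t=0,\ |x-x_0|\leq r_0(x_0)}|\Phi|\Big).
\end{align}
\end{lem}

\begin{proof}
Otherwise there are counterexamples $W_j,x_j,S_j$ with $\epsilon_\Lambda=1/j$ and $C_\Lambda=j$. Let $\Theta_j$ be the supremum of the left side over $s\in[r_0(x_j),S_j]$. Choose $s_j$ in this interval with $\mu_j(x_j,s_j)\geq a_j/2$, where $a_j=\Theta_js_j^\Lambda$. Since $a_j/2\leq\mu_j(x_j,S_j)\leq\Theta_jS_j^\Lambda/j$, we have $S_j/s_j\rightarrow\infty$. Also $\mu_j(x_j,Rs_j)\leq a_jR^\Lambda$ whenever $r_0(x_j)\leq Rs_j\leq S_j$. Lemma \ref{compact} produces a nonzero Jacobi field $W_\infty$ of polynomial growth on some $\mathcal C^T$.

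If $T=0$, then $|W_\infty|/H^2\leq\rho^\Lambda$ everywhere, so $W_\infty=0$ by Lemma \ref{liouville}(i). Suppose $T>0$. The supremum in \eqref{eq:three} is at most $a_j/j$, so $W_\infty$ vanishes on $\{t=0,\ |x|^2<2mT\}$. Then $W_\infty=0$ by Lemma \ref{liouville}(ii). Both cases are contradictory.
\end{proof}

Suppose that a second flow $M'$ is the normal graph of $W$ over part of $M$, and that
\begin{align}\label{eq:eps1}
\epsilon_1:=|W|/r+|\nabla W|+r|\nabla^2W|
\end{align}
is small. The equation for $W$ has the Jacobi equation as its linear part. The remaining terms are at least quadratic, and they are affine in $\nabla^2W$. By \eqref{eq:geom} and scaling, $W$ is therefore a $C\epsilon_1$-Jacobi field.

\begin{proof}[Proof of Theorem \ref{local}]
Section \ref{sec:geom} applies to both flows, with the same function $r$. So near the origin $M'$ is the normal graph of a function $W$ over $M$, with $r^{l-1}\nabla^lW=o(1)$ for all $l\geq0$. At $t=0$, $|W|$ is comparable to $|u_0-u_0'|$ pointwise. Define
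\begin{align*}
\Lambda_*:=\sup\{\Lambda\ |\ \mu(0,s)=O(s^\Lambda)\text{ as }s\rightarrow0\}.
\end{align*}
Since $|\Phi|\leq Cr^3$, we have $\Lambda_*\geq3$.

Suppose $\Lambda_*=\infty$. As $r\geq c\rho L^{-1/2}$, the function $W$ vanishes to infinite order in $\rho$. By interpolation so does $\epsilon_1$. Proposition \ref{key} gives \eqref{eq:gauss}, and letting $t\rightarrow0$ shows that $u_0=u_0'$ near the origin.

Suppose now that $\Lambda_*<\infty$, and put $\alpha=\Lambda_*-2$. The definition of $\Lambda_*$ gives $D(x)\leq|x|^{\alpha+o(1)}$. If the reverse inequality fails, there are $\alpha'>\alpha$ and $x_j\rightarrow0$ with $D(x_j)\leq|x_j|^{\alpha'}$. Choose $\Lambda\in(\alpha+2,\alpha'+2)$ with $\Lambda-2\notin\cE$. Apply Lemma \ref{scales} at $x_j$ with a fixed small $S$. The last term of \eqref{eq:three} is at most $Cr_0(x_j)^{2-\Lambda}|x_j|^{\alpha'}$, which tends to zero. For fixed $s\leq S$ and large $j$, we obtain $\mu(0,s/2)\leq\mu(x_j,s)\leq Cs^\Lambda$. This contradicts $\Lambda>\Lambda_*$, and \eqref{eq:local} follows.

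Finally, suppose that $\alpha\notin\cE$. Choose $0<\alpha_1<\alpha<\alpha_2$ with $[\alpha_1,\alpha_2]\cap\cE=\emptyset$, and let $\omega_j(s)=s^{\alpha_2+2}+s^{\alpha_1+2}/j$. The numbers $\Theta_j=\sup_{s\leq\delta_0}\mu(0,s)/\omega_j(s)$ are finite and tend to infinity. Choose $s_j$ with $\mu(0,s_j)\geq a_j/2$, where $a_j=\Theta_j\omega_j(s_j)$. Then $s_j\rightarrow0$. Lemma \ref{compact} yields a nonzero Jacobi field on $\mathcal C^0$ with $|W_\infty|/H^2\leq\rho^{\alpha_1+2}+\rho^{\alpha_2+2}$. This contradicts Lemma \ref{liouville}(i).
\end{proof}

We record what the proof gives when the profiles agree on one horn. Then \eqref{eq:local} is impossible, so $\Lambda_*=\infty$. Thus
\begin{align}\label{eq:onehorn}
u_0=u_0'\text{ on one horn}\quad\Longrightarrow\quad u_0=u_0'\text{ near }0,\text{ and \eqref{eq:gauss} holds.}
\end{align}

\section{Recognition of a singularity from its profile}\label{sec:recog}

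To apply \eqref{eq:onehorn} to a tame competitor, we must read off the type of its singularities from a single time slice. We use three known results.
\begin{itemize}
\item[(a)] A smooth graphical MCF is analytic in space and of Gevrey class $2$ in time. That is, locally $|\partial_t^jf|\leq C^{j+1}(j!)^2$ for the graph function $f$ \cite{KN}.
\item[(b)] An end of a shrinker that is smoothly asymptotic to a plane, in the conical sense, lies in that plane \cite{Wa1}. An end that is a graph over a half of $\R\times\Sp^1_{\sqrt2}$, and decays to it with all derivatives faster than every power of $|y|$, lies in that cylinder \cite{Wa2}.
\item[(c)] A nonempty ancient flow in $\R^3$ with entropy at most that of the cylinder is a plane, a round shrinking sphere or cylinder, a bowl soliton, or an ancient oval \cite[Theorem 1.2]{CHH}.
\end{itemize}

\begin{lem}\label{regular}
Let $\Sigma_0$ be a connected analytic hypersurface, not necessarily complete. Let $M'$ be a flow that is tame at $(X,t)$ for every $X\in\Sigma_0\cap M'_t$. If $M'_t$ contains a nonempty open subset of $\Sigma_0$, then every $X\in\Sigma_0$ is a regular point of $M'$ at time $t$, and $M'_t=\Sigma_0$ near $X$.
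\end{lem}

\begin{proof}
Let $O$ be the interior of $M'_t\cap\Sigma_0$ in $\Sigma_0$. It suffices to prove the conclusion at points $X$ in the closure of a small geodesic ball contained in $O$. Indeed, if $O\neq\Sigma_0$, then some such $X$ lies on $\partial O$, and the conclusion would put it in $O$.

The time zero slice of a tangent flow at such a point $(X,t)$ contains a half-hyperplane. This excludes spheres and cylinders. So under (T1) the point is regular, and $M'_t=\Sigma_0$ near $X$ by analyticity. This proves the lemma when (T1) holds at all the points concerned.

Under (T2), apply the case just proved to the tangent flow at time zero, taking for $\Sigma_0$ the plane that contains the half-plane, punctured at the origin. It follows that the shrinker $\Sigma$ has an end smoothly asymptotic to this plane. By (b), analyticity and connectedness, $\Sigma$ is the plane. So (T1) holds at $(X,t)$.
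\end{proof}

\begin{lem}\label{horn}
Let $M$ have a nondegenerate cylindrical singularity at $(0,0)$. Suppose that $M'_0$ contains a horn of $M_0$ and that $M'$ is tame at $(0,0)$. Then $M'$ has a nondegenerate singularity at $(0,0)$, modelled on the same cylinder.
\end{lem}

\begin{proof}
The horn has unbounded curvature, so $(0,0)$ is singular for $M'$. Let $\omega\in\R^k$ be a unit vector in a direction of the horn. The time zero slice of every tangent flow of $M'$ contains the ray through $(\omega,0)$.

\smallskip
\emph{Case \textup{(T1)}.} The tangent flow must be a cylinder whose axis $\mathcal A$ contains $(\omega,0)$. Let $m'$ and $q'$ be its data in Theorem \ref{normal}. Blow up both flows at $x_j=\omega/j$, at the scales $s_j=|x_j|\,\ell(|x_j|)^{-1/2}$. By Lemma \ref{limits}, the time zero slices of the limits satisfy
\begin{align*}
\{|z|^2=m\}\subset\{\operatorname{dist}(\cdot,\mathcal A)^2=m'q'(\omega)\}.
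\end{align*}
For dimensional reasons $q'(\omega)>0$. Both sets are then complete connected hypersurfaces, so they are equal. Hence $\mathcal A=\R^k\times\{0\}$, $m'=m$ and $q'(\omega)=1$. If $k\geq2$, every unit vector $\omega$ is allowed. So for all $k$ we get $q'(y)=|y|^2$.

\smallskip
\emph{Case \textup{(T2)}.} Here $k=m=1$, and we may take $\omega=1$. We show that (T1) holds. Let $\sqrt{-t}\,\Sigma$ be the tangent flow along scales $\lambda_j\rightarrow0$. After dilation by $1/\lambda_j$, the curvature of the horn at $x=1$ tends to infinity. So the point $x=1$, $z=0$, $t=0$ is singular for the tangent flow, and by (T2) it has the density of the cylinder.

We claim that for each $\epsilon>0$ there is $\kappa\in(0,\frac12)$ with the following property for large $j$. Over the closure of $P(\lambda_j,\kappa\lambda_j)$, the part of $M'$ in $\{|z|\leq2r\}$ is a smooth normal graph $W$ over $M$ with $\epsilon_1\leq\epsilon$.

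If not, then along a subsequence this fails at points $(x_j,t_j)$ with $|x_j-\lambda_j|+\sqrt{|t_j|}=o(\lambda_j)$. Blow up both flows at the point $(x_j,0)$ and time zero, at the scales $s_j=r(x_j,t_j)=o(\lambda_j)$. The limit of $M$ is some $\mathcal C^T$. By the monotonicity formula, the entropy of the limit of $M'$ is at most the density found above, so this limit is in the list (c). Its time zero slice contains that of $\mathcal C^T$. If $T>0$, that slice is a round cylinder. If $T=0$, it is a line, which consists of singular points because the curvature of the rescaled horns blows up. In either case the only possibility in the list is $\mathcal C^T$ itself. So both flows converge smoothly to $\mathcal C^T$ near the time $\lim t_j/s_j^2=T-\frac12$. This contradiction proves the claim.

Since $M'_0$ contains the horn, $W=0$ at $t=0$. Given $\Lambda>0$ with $\Lambda-2\notin\cE$, choose $\epsilon$ so that Lemma \ref{scales} applies with $x_0=\lambda_j$ and $S=\kappa\lambda_j$. As $|\Phi|\leq CS^3$, we obtain
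\begin{align*}
\mu(\lambda_j,s)\leq C_\Lambda'\,\lambda_j^3\,(s/\lambda_j)^\Lambda\quad\text{for }r_0(\lambda_j)\leq s\leq\kappa\lambda_j.
\end{align*}
Dilate by $1/\lambda_j$ and let $j\rightarrow\infty$. For small $|t|$, the surface $\sqrt{-t}\,\Sigma$ contains a graph over $\mathcal C^0\cap\{|x-1|\leq\sqrt{|t|}\}$ of height $O(|t|^{\Lambda/2-1})$, and this is its only sheet near that piece of the cylinder. Thus $\Sigma$ has an end that is a graph over a half-cylinder, of height $O(y^{3-\Lambda})$ for arbitrarily large $\Lambda$. All derivatives of the height are bounded by interior estimates, so by interpolation they also decay faster than every power. By (b), analyticity and connectedness, $\Sigma$ is the cylinder.
\end{proof}

\section{Proof of the main theorem}

We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal T$ be the set of $t\in(0,t_0]$ for which $M'_t$ contains a nonempty open subset of the regular part of $M_t$. By assumption $t_0\in\mathcal T$.

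\smallskip
\emph{Step 1. The slices agree across singular points.} Fix a time in $\mathcal T$, and in Steps 1 and 2 translate it to $0$. Let $\mathcal Z$ be the set of points of $M_0$ at which both flows are regular and near which $M_0=M_0'$. By Lemma \ref{regular}, $\mathcal Z$ is a nonempty union of components of the regular part of $M_0$. Let $\mathcal K$ be its closure.

A spherical singular point is isolated in $M_0$, so it is not in $\mathcal K$. Hence every point of $\mathcal K\setminus\mathcal Z$ is a nondegenerate cylindrical singularity of $M$ with a horn in $\mathcal Z$. By Lemma \ref{horn} and \eqref{eq:onehorn}, $M'$ has a singularity of the same kind there, and $M_0=M'_0$ in a full neighbourhood. So the compact set $\mathcal K$ is open in both $M_0$ and $M'_0$.

For small $t<0$, the part $\mathcal K_t$ of $M_t$ near $\mathcal K$ is therefore a nonempty closed smooth hypersurface. The part of $M'_t$ near $\mathcal K$ is the normal graph of a function $W$ over $\mathcal K_t$. We claim that for some $c>0$,
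\begin{align}\label{eq:global}
I(t):=\int_{\mathcal K_t}W^2\leq Ce^{-c/|t|}.
\end{align}
Near the singular points this is contained in \eqref{eq:onehorn}. Near a point of $\mathcal Z$, write the two flows as graphs of $f$ and $f'$ over one hyperplane. These agree at $t=0$, and by the equation so do all their time derivatives. By (a) and Taylor's theorem, $|f-f'|\leq C^{j+1}j!\,|t|^j$ for all $j$. Optimizing in $j$ gives $|f-f'|\leq Ce^{-c/|t|}$. A finite covering of $\mathcal K$ proves \eqref{eq:global}.

\smallskip
\emph{Step 2. The agreement extends backward in time.} By \eqref{eq:geom} and $r^2\geq2m|t|$ near the singular points, and by smoothness elsewhere, we have uniformly on $\mathcal K_t$ as $t\rightarrow0$
\begin{gather*}
2HA\leq\frac{1+o(1)}{|t|}\,\mathrm{Id},\qquad|A|\leq C|t|^{-1/2},\qquad|\nabla A|\leq C|t|^{-1},\\
|(\partial_t-\Delta)W|\leq o(1)\,|t|^{-1/2}|\nabla W|+C|t|^{-1}|W|.
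\end{gather*}
Apply Lemma \ref{freq} to the unrescaled flow $\mathcal K_t$, with $\psi=W$, $\phi=-H$, $Y=0$ and $V=0$. By Young's inequality there is $t_1<0$ such that, for $t\in(t_1,0)$ with $I(t)>0$,
\begin{align*}
N'\leq\frac3{2|t|}N+\frac C{t^2},\qquad(\ln I)'\geq-3N-\frac C{|t|}.
\end{align*}
Suppose that $I(t_2)>0$ for some $t_2\in(t_1,0)$. Integrating from $t_2$, we find $N\leq C|t|^{-3/2}$, and then $I(t)\geq\exp(-C|t|^{-1/2})$ for all $t\in[t_2,0)$. This contradicts \eqref{eq:global}. Hence $W\equiv0$ on $(t_1,0)$.

We return to the original time variable. We have shown that if $t\in\mathcal T$, then $\mathcal T$ contains all slightly earlier times.

\smallskip
\emph{Step 3. The agreement reaches the initial time.} Let $t_*\geq0$ be minimal with $(t_*,t_0]\subset\mathcal T$. By Step 2, $t_*<t_0$. Suppose that $t_*>0$. On some interval $(t_*,t_*+\epsilon)$, the flow $M$ is a finite union of smooth flows of closed connected hypersurfaces. By Lemma \ref{regular}, one of these, say $\Sigma_t$, is contained in $M'_t$ along a sequence $t_j\downarrow t_*$.

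A subsequence of $\Sigma_{t_j}$ converges to a compact connected subset of $M_{t_*}\cap M'_{t_*}$. This set is not a point, since $\Sigma_t$ would otherwise become extinct before $t_*+\epsilon$ by comparison with spheres. As $M$ has finitely many singular points, the set contains a regular point $X$ of $M_{t_*}$. Near $X$, the slice $M_{t_j}$ is a single connected sheet that meets $\Sigma_{t_j}$, so this sheet lies in $M'_{t_j}$. Hence $M'_{t_*}$ contains a neighbourhood of $X$ in $M_{t_*}$, and $t_*\in\mathcal T$. By Step 2 this contradicts the choice of $t_*$.

Thus $\mathcal T=(0,t_0]$. For small $t>0$ both slices are smooth, closed and connected, so $M_t=M'_t$ by Lemma \ref{regular}. The initial hypersurfaces therefore agree. A flow with only multiplicity one spherical and cylindrical singularities is the unique flow with its initial data \cite{HW,BL}. So $M_t=M'_t$ for all $t\geq0$.
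\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Corollary 1.4]{BK} and \cite[Theorem 1]{DHS}, the initial data with nondegenerate flow are $C^2$-dense among closed embedded surfaces in $\R^3$, and among closed embedded mean convex hypersurfaces in $\R^{n+1}$. Before extinction, each slice of such a flow is infinite, so it has a regular point. The competing flows in (i) and (ii) are tame, and Theorem \ref{main} applies. For (iii), apply the theorem to $M$ and its preimage under the isometry.
\end{proof}

\end{document}
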